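# Classification of gradient blow-up for the diffusive Hamilton–Jacobi equation in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_t-\Delta u=|\nabla u|^p$, for any $p>2$, with zero Dirichlet data in any smooth bounded domain. At every gradient blow-up point, the boundary quantity $u_\nu^{2-p}$ equals a nonzero parabolically homogeneous polynomial of even degree, up to higher order terms. This polynomial governs the blow-up rate, the tangential profile and the subsequent loss of the boundary condition. Every strictly positive homogeneous polynomial occurs, at any prescribed boundary point. For almost every initial datum on any increasing ray of blow-up data, $\|\nabla u(t)\|_\infty\sim L(T-t)^{-1/(p-2)}$. No symmetry, convexity or monotonicity is assumed.

## 1. Introduction

Let $p>2$, $n\ge2$, and let $\Omega\subset\mathbb R^n$ be a bounded $C^\infty$ domain with inward normal $\nu$. Consider
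$$u_t-\Delta u=|\nabla u|^p\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad u(\cdot,0)=u_0\in\mathcal X, \tag{1.1}$$
where $\mathcal X=\{u_0\in C^1(\overline\Omega):u_0\ge0,\ u_0|_{\partial\Omega}=0\}$.

For large data the classical solution ceases to exist at a finite time $T=T(u_0)$, by gradient blow-up (GBU). A *GBU point* is a point near which $\nabla u$ is unbounded as $t\uparrow T$. All such points lie on $\partial\Omega$. The solution continues as a global viscosity solution [BD], still denoted by $u$, which may become positive on $\partial\Omega$.

### Previous results

The lower bound $\|\nabla u(t)\|_\infty\ge c(T-t)^{-1/(p-2)}$ always holds [CG, GH, PS3]. Chabi [C] recently extended it to a class of unbounded solutions in a half-space. The matching upper bound was conjectured in [CG] from numerical evidence.

For one-dimensional and radial solutions, Mizoguchi and Souplet [MS] obtained a complete classification. The rates are $(T-t)^{-\ell/(p-2)}$ with $\ell=1,2,\dots$, all of them occur, and only $\ell=1$ is stable. Their proof uses intersection numbers and braids, which are one-dimensional tools.

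For nonradial solutions, the best results we know are the following.

- Filippucci, Pucci and Souplet [FPS] determined the final profile in the normal direction. They list the time rate and the tangential profile as open, and suspect that various tangential profiles exist [FPS, Remark 1.3(b)].
- Attouchi and Souplet [AS] proved the upper bound $C(T-t)^{-1/(p-2)}$ for time-increasing solutions, in convex domains when $p<3$ and in balls and annuli when $p\le3$. In general domains with $p\le3$ they lose an $\varepsilon$ in the exponent. They allow a forcing term, and leave $p>3$ open.
- Porretta and Souplet [PS1] found the tangential profile $|x|^{-2/(p-2)}$ for a class of symmetric solutions, with $n=2$, $p\le3$ and a locally flat boundary.
- Single-point GBU was constructed in certain planar domains [LS, E].

The restriction $p\le3$ is also discussed in the recent work [N] on the stationary state-constraint problem.

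### Main results

For $x\in\partial\Omega$ and $t>0$, set
$$u_\nu(x,t)=\liminf_{y\downarrow0}\frac{u(x+y\nu,t)}{y}\in(0,\infty],\qquad \Phi=u_\nu^{2-p}-(p-2)u .$$
Thus $\Phi_+=u_\nu^{2-p}$ and $\Phi_-=(p-2)u$. For $t<T$, $u_\nu$ is the classical normal derivative and $\Phi=u_\nu^{2-p}$.

Near $a\in\partial\Omega$, we parametrize $x\in\partial\Omega$ by the projection $\xi\in\mathbb R^{n-1}$ of $x-a$ onto the tangent plane. Degrees of polynomials are parabolic: space variables count once and time counts twice.

**Theorem 1 (classification).** *Let $T<\infty$ and let $a$ be any GBU point. There are an integer $\ell\ge1$ and a polynomial $P_a(\xi,\tau)\not\equiv0$, homogeneous of degree $2\ell$ and nonnegative for $\tau\ge0$, such that*
$$\Phi(x,t)=P_a(\xi,T-t)+O\big((|\xi|^2+|T-t|)^{\ell+\alpha}\big) \tag{1.2}$$
*as $(x,t)\to(a,T)$ with $x\in\partial\Omega$, on both sides of $t=T$. Here $\alpha>0$ depends only on $p$.*

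In particular, locally uniformly in $\xi$ and with values in $(0,\infty]$,
$$\lim_{t\uparrow T}\,(T-t)^{\frac{\ell}{p-2}}\,u_\nu\big(\xi\sqrt{T-t},\,t\big)=P_a(\xi,1)^{-\frac1{p-2}} .$$
The final tangential profile is $u_\nu(\xi,T)\sim P_a(\xi,0)^{-1/(p-2)}$ in every direction where $P_a(\cdot,0)\neq0$. After time $T$, the boundary values of $u$ are $(P_a)_-/(p-2)$ to leading order. Inserting (1.2) in (2.2) below gives the space-time profile inside $\Omega$.

Put $c_a=\partial_\tau P_a(0,0)\ge0$. If $c_a>0$, then $\ell=1$ and $P_a$ is $c_a\tau$ plus a nonnegative quadratic form in $\xi$.

**Theorem 2 (the generic rate).**

1. *For every GBU solution, with the minimum taken over all GBU points,*
$$\lim_{t\uparrow T}\,(T-t)^{\frac1{p-2}}\|\nabla u(t)\|_\infty=\big(\min_a c_a\big)^{-\frac1{p-2}}\in(0,\infty].$$
2. *If $u_t\ge0$ near a GBU point $a$ for $t<T$ close to $T$, then $c_a>0$.*
3. *Let $u_0,g\in\mathcal X$ with $g\not\equiv0$. For almost every $\lambda>0$ such that $T(u_0+\lambda g)<\infty$, the solution with data $u_0+\lambda g$ has $c_a>0$ at all its GBU points. Hence the limit in part 1 is finite, and $u(a,t)\sim c_a(t-T)/(p-2)$ as $t\downarrow T$.*

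For the unforced equation, parts 1 and 2 remove the restrictions on $p$ and on the geometry in [AS].

**Theorem 3 (existence).** *Let $a\in\partial\Omega$. Let $P(\xi,\tau)$ be a homogeneous polynomial of degree $2\ell\ge2$ that is positive on $\{\tau\ge0\}\setminus\{0\}$. There is $0\le u_0\in C_c^\infty(\Omega)$ for which $T<\infty$, $a$ is the only GBU point, and $P_a=P$. For this solution,*
$$\|\nabla u(t)\|_\infty\sim\big(\min_\xi P(\xi,1)\big)^{-\frac1{p-2}}(T-t)^{-\frac{\ell}{p-2}} .$$

For example, $P=\tau^\ell+|\xi|^{2\ell}$ gives the tangential profile $|\xi|^{-2\ell/(p-2)}$. This confirms the non-universality suspected in [FPS].

Along the zero set of $P_a$, (1.2) gives only a lower bound for $u_\nu$. We do not determine the next term there, nor whether every nonnegative $P$ with nontrivial zeros occurs.

### Method

As in [HV, MS], we linearize around a singular steady state $W$. The linearization fails in a thin boundary layer, but a single barrier controls that layer and identifies $\Phi$ with the trace of a linear solution. A Campanato-type iteration then gives (1.2), unless $u-W$ vanishes to infinite order.

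To exclude infinite order vanishing, we replace intersection numbers by unique continuation. In that case the layer is thinner than any power of the scale $r$. We can therefore apply a Carleman estimate to $u_t$ with parameter $r^{-\Lambda}$, for every $\Lambda$. The resulting decay forces $u_t(\cdot,T)\equiv0$, which is impossible.

The Carleman weight is of the type used in [EF]. The use of ordered families in Theorem 2 is in the spirit of [FRS]. Theorem 3 uses topological shooting, as in [HV].

## 2. Preliminaries

### 2.1 Notation

Set
$$\beta=\tfrac1{p-1},\quad c_p=\tfrac{\beta^\beta}{1-\beta},\quad \gamma=\tfrac14\min(\beta,1-\beta),\quad \kappa=\tfrac\gamma4,\quad \mathbf b(\mathbf q)=p|\mathbf q|^{p-2}\mathbf q .$$
Let $y\in C^\infty(\overline\Omega)$ be positive in $\Omega$ and equal to $\operatorname{dist}(\cdot,\partial\Omega)$ near $\partial\Omega$. There we put $\nu=\nabla y$ and write $\pi x$ for the nearest boundary point.

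Extending $\xi$ by $\xi(x)=\xi(\pi x)$ gives coordinates $(\xi,y)$ near $a$. Their differential at $a$ is an isometry, and $\nabla\xi_i\perp\nu$. We write $s=t-T=-\tau$ and
$$Q_r=\{|\xi|<r,\ 0<y<r,\ |s|<r^2\},\qquad \|F\|_r=\sup_{Q_r}\,(y/r)^\gamma|F| .$$
The face $\{y=0\}$ of $Q_r$ is $Q_r'$. Finally, $\mathcal L=\partial_t-\Delta-\mathbf b(\nabla u)\cdot\nabla$, so that $\mathcal Lu_t=0$.

### 2.2 Quoted results

Besides standard linear parabolic theory, we use four results.

**(Q1)** ([BD]; [PS2, §3].) The solution $u$ is continuous on $\overline\Omega\times[0,\infty)$ and classical in $\Omega\times(0,\infty)$. In $\Omega$ it is the increasing limit of the classical solutions $u^{(j)}$ of (1.1) with nonlinearity $\min(|\nabla u|^p,j^{p-2}|\nabla u|^2)$. The flow preserves order and is a contraction in $L^\infty$. Also, $u_t$ is bounded for $t\ge t_0>0$.

**(Q2)** ([CS, Theorem 8].) A classical solution of the equation in $B_R\times(0,R^2]$ with oscillation at most $\omega$ satisfies $|\nabla u|\le C(\omega/R+(\omega/R^2)^{1/p})$ in $B_{R/2}\times(R^2/2,R^2]$.

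**(Q3)** ([FPS, Theorems 1.2–1.4].) Let $T<\infty$. Then $|\nabla u|\le Cy^{-\beta}$ for $t\le T$. Near $\partial\Omega$, for $T/2\le t<T$ and each $\varepsilon>0$,
$$|\nabla u|\le(1+\varepsilon)u_\nu+C_\varepsilon. \tag{2.1}$$
If $a$ is a GBU point, then as $x\to a$ and $t\uparrow T$ we have $u_\nu\to\infty$ and
$$u_\nu^{1-p}(x,t)=u_\nu^{1-p}(\pi x,t)+(p-1+o(1))y,\qquad u_\nu^{1-p}(\pi x,t)=u_\nu^{1-p}(a,t)+o(|\xi|). \tag{2.2}$$

**(Q4)** ([EFV, Theorem 2].) If $|w_t-\Delta w|\le M|\nabla w|$ and $|w|\le1$ in $B_4\times[-16,0]$, and $0<\varepsilon\le1/2$, then
$$\|w(\cdot,0)\|_{L^2(B_1)}\le C\|w(\cdot,0)\|_{L^2(B_\varepsilon)}^{\vartheta},$$
where $C$ and $\vartheta\in(0,1)$ depend only on $n,M,\varepsilon$.

We record some consequences. By (Q3), $\Phi\ge0$ for $t\le T$, and
$$\|\nabla u(t)\|_\infty\sim\max_{\partial\Omega}u_\nu(\cdot,t)\quad\text{as }t\uparrow T. \tag{2.3}$$
Let $t\uparrow T$ in (2.2), integrate $u_\nu$ in $y$, and use the bound on $u_t$. At a GBU point this gives
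$$\sup_{Q_r}|u-c_py^{1-\beta}|=o(r^{1-\beta}),\qquad \Phi(a,T)=0. \tag{2.4}$$
Finally,
$$u_t(\cdot,t)\text{ does not vanish identically on any ball, for }0<t\le T. \tag{2.5}$$
Otherwise (Q4) would make $u(\cdot,t)$ a steady state in $\Omega$ with zero boundary values. The strong maximum principle would give $u(\cdot,t)\equiv0$, contradicting (2.4).

### 2.3 Approximate steady states

**Lemma 2.1.** *There is a positive $A\in C^\infty(\overline\Omega)$, equal to $c_p$ on $\partial\Omega$, such that for $W=y^{1-\beta}A$ the error $E=\Delta W+|\nabla W|^p$ vanishes to infinite order on $\partial\Omega$, together with its derivatives.*

*Proof.* The field $y^\beta\nabla W=(1-\beta)A\nu+y\nabla A$ is smooth and nonzero near $\partial\Omega$. Hence $y^{1+\beta}E$ is smooth there, and it vanishes on $\partial\Omega$ by the choice of $c_p$.

Adding $y^kA_k(\pi x)$ to $A$, with $k\ge1$, changes $y^{1+\beta}E$ by
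$$(k+1)(k+1-\beta)A_ky^k+O(y^{k+1}).$$
Choose the $A_k$ successively and apply Borel's lemma. ∎

From now on $v=u-W$. Note that
$$\mathbf b(\nabla W)=\frac{1+\beta}{y}\,\nu+O(1). \tag{2.6}$$
For small $\zeta\in\mathbb R$, define $h\ge0$ by $c_ph^{1-\beta}=\zeta_-$, and set
$$V_\zeta=W(\xi,y+h)-W(\xi,h)+\zeta_+ .$$
For small $y$ and every $k$,
$$\nabla V_\zeta=\beta^\beta(y+h)^{-\beta}\big(\nu+O(y+h)\big), \tag{2.7}$$
$$|V_\zeta-W|\le2|\zeta|,\qquad |V_\zeta-W-\zeta|\le Chy^{-\beta}, \tag{2.8}$$
$$\big|\Delta V_\zeta+|\nabla V_\zeta|^p\big|\le C_k(|\zeta|+y^k). \tag{2.9}$$

The first two lines follow from the form of $W$. For (2.9), compare with $E(\xi,y+h)$. The metric coefficients at heights $y$ and $y+h$ differ by $O(h)$, and tangential derivatives of $W$ are $O(y^{2-\beta})$. So the Laplacians differ by $O(h(y+h)^{-\beta})$ and the gradient terms by $O(h)$.

Since $\beta^{\beta(2-p)}=(p-2)c_p$, the quantity $\Phi$ computed for $V_\zeta$ is
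$$\Phi[V_\zeta]=-(p-2)\zeta\,(1+O(h)). \tag{2.10}$$

### 2.4 The model operator

Let
$$L=\partial_s-\Delta_\xi-\partial_y^2-\frac{1+\beta}{y}\partial_y,\qquad\text{so that}\qquad L\,y^{-\gamma}=\gamma(\beta-\gamma)y^{-2-\gamma}>0. \tag{2.11}$$
Its heat kernel with respect to $\bar y^{1+\beta}d\bar\xi\,d\bar y$ is the classical Gauss–Bessel kernel
$$\Gamma=c\,t^{-\frac{n+1+\beta}2}\int_{-1}^1\exp\Big(-\frac{|\xi-\bar\xi|^2+y^2+\bar y^2-2\theta y\bar y}{4t}\Big)(1-\theta^2)^{\frac{\beta-1}2}\,d\theta .$$

**Lemma 2.2.** *A bounded solution of $Lz=0$ in $Q_r$ extends smoothly and evenly across $y=0$. Its derivatives of parabolic order $j$ are bounded in $Q_{r/2}$ by $C_jr^{-j}\|z\|_r$.*

*Proof.* Take $r=1$ and a cutoff $\chi$, even in $y$ and equal to $1$ on $Q_{3/4}$. Apply Green's formula to $\chi z$ and $\Gamma$ in $\{\bar y>\varepsilon\}$. Since $|\nabla z|\le C/\bar y$, the boundary terms are $O(\varepsilon^\beta)$.

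Thus, in $Q_{1/2}$, $z$ is the integral of $z$ against a combination of $\Gamma$ and $\bar\nabla\Gamma$ supported where $\chi$ is not constant. This kernel is smooth and even in $y$, with bounded derivatives. ∎

An *$L$-polynomial* is a polynomial $Z=\sum y^{2k}Z^{(k)}(\xi,s)$ with $LZ=0$. This means
$$(2k+2)(2k+2+\beta)Z^{(k+1)}=(\partial_s-\Delta_\xi)Z^{(k)}.$$
Hence $Z\mapsto Z|_{y=0}$ is a bijection onto the polynomials in $(\xi,s)$, and it preserves homogeneity. Taylor polynomials of the solutions in Lemma 2.2 are $L$-polynomials.

## 3. Reduction to the linear equation

Up to and including Corollary 3.4, except in Lemma 3.1(ii), $a$ is any boundary point and $T$ is any reference time. The constants do not depend on $u$, $a$ or $T$.

### 3.1 The boundary layer

For $0<\delta\le1$, consider the *box*
$$D=\{|\xi-\xi_0|<\rho,\ 0<y<\delta\rho,\ s_0-\rho^2<s\le s_0\}.$$
Its *lid* is the face $y=\delta\rho$. Its *axis* is the segment $\xi=\xi_0$, $s=s_0$.

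**Lemma 3.1.** *There are $K\ge1$ and $\varepsilon_1>0$ with the following property. Let $\rho\le\varepsilon_1$, $M>0$ and $M_1\ge-M$. Suppose that $F\le M$ in $D$ and $F\le M_1$ on the lid. Then*
$$F\le(M_1+4K\delta M)_+\quad\text{on the axis}$$
*in each of the following cases.*

*(i) $F=\pm(u-V_\zeta)$, where $M,|\zeta|\le\varepsilon_1\rho^{1-\beta}$ and $\big|\Delta V_\zeta+|\nabla V_\zeta|^p\big|\le M\rho^{-2}$ in $D$.*

*(ii) $F=\pm u_t$, where $T$ is the blow-up time, $D\subset\{T/2<t<T\}$, and $\rho$ is small depending on $u$.*

*Proof.* Put $\psi_0=K(\delta+\delta^2)$ and
$$\psi=\frac{|\xi-\xi_0|^2+s_0-s}{\rho^2}+\psi_0-K\Big(\frac y\rho+\frac{y^2}{\rho^2}\Big),\qquad \bar F=\max(M_1,-2M\psi_0)+2M\psi .$$
Then $\bar F\ge0$ on $\{y=0\}$, and $\bar F\ge F$ on the rest of the parabolic boundary. It suffices to prove $F\le\bar F$ in $D$. For $K$ large and $\rho$ small,
$$(\partial_t-\Delta)\psi\ge\frac K{\rho^2},\qquad|\nabla\psi|\le\frac{4K}\rho,\qquad \mathbf q\cdot\nabla\psi\le-\frac{K|\mathbf q|}{8\rho}\ \text{ if }\ \mathbf q\cdot\nu\ge\frac{|\mathbf q|}4. \tag{3.1}$$
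In case (i), write $V=V_\zeta$. By (2.7) and (3.1), for small $\varepsilon_1$,
$$|\nabla V+\nabla\bar F|\le|\nabla V|\le|\nabla V-\nabla\bar F|.$$
So $V+\bar F$ is a strict supersolution of the equation, and $V-\bar F$ is a strict subsolution.

If $F=u-V$, compare $V+\bar F$ with the subsolutions $u^{(j)}\le u$, which vanish on $\partial\Omega$. Then let $j\to\infty$.

If $F=V-u$ and $\zeta\le0$, compare $V-\bar F$ with $u$, using $V=0\le u$ on $\partial\Omega$.

If $F=V-u$ and $\zeta>0$, convexity gives
$$(\partial_t-\Delta-\mathbf b(\nabla W)\cdot\nabla)F\le|E|\le M\rho^{-2}.$$
By (2.6), (2.11) and (3.1), we may compare $F$ with $\bar F+\varepsilon y^{-\gamma}$. No condition at $y=0$ is needed. Let $\varepsilon\to0$.

In case (ii), (2.1) and (3.1) give $\mathbf b(\nabla u)\cdot\nabla\psi\le CK/\rho$. Hence $\mathcal L\bar F>0$ for small $\rho$, while $\mathcal LF=0$ and $F=0$ on $\partial\Omega$. ∎

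### 3.2 Linear approximation

**Proposition 3.2.** *Fix $k\ge1$. Suppose that $|v|\le M$ in $Q_r$, that $M\ge r^k$, and that $\eta:=(r+Mr^{\beta-1})^{\gamma/2}$ is sufficiently small. Then there is a solution of $Lz=0$ in $Q_{r/2}$, with $|z|\le M$, such that*

*(a) $\|v-z\|_{r/2}\le C\eta^2M$;*

*(b) $|v|\le2|z|+C\eta M$ in $Q_{r/8}$;*

*(c) $|\Phi+(p-2)z|\le C\eta M$ on $Q_{r/8}'$.*

*Proof.* Let $h_0=M^{1/(1-\beta)}$. Then $r\le\eta^2$ and $(h_0/r)^\gamma\le\eta^2$.

Take a point of $Q_{r/2}$ with $y\ge h_0$. On a cylinder of radius $y/4$ around it, $u$ has oscillation $O(y^{1-\beta})$. So (Q2) gives $|\nabla u|\le Cy^{-\beta}$ on a smaller cylinder. There $v$ solves a linear equation with drift $O(1/y)$ and source $E$. Scaled interior $L^q$ and Schauder estimates give
$$y|\nabla v|+y^2\big(|D^2v|+|v_t|\big)\le CM. \tag{3.2}$$
Since $\beta(p-2)=1-\beta$, Taylor's formula gives
$$v_t-\Delta v-\mathbf b(\nabla W)\cdot\nabla v=E+O\big(y^{\beta-1}|\nabla v|^2\big).$$
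By (2.6) and (3.2), for $y\ge h_0$,
$$|Lv|\le CMy^{-2}\big(r+(h_0/y)^{1-\beta}\big)\le C\eta^2My^{-2}(r/y)^\gamma .$$

For $\varepsilon<h_0$, solve $Lz_\varepsilon=0$ in $Q_{r/2}\cap\{y>\varepsilon\}$ with $z_\varepsilon=v$ on the parabolic boundary. Then $|z_\varepsilon|\le M$. For $y\le h_0$ we have $|v-z_\varepsilon|\le2M\le2\eta^2M(r/y)^\gamma$. By (2.11) and comparison in $\{y>h_0\}$, we get $|v-z_\varepsilon|\le C\eta^2M(r/y)^\gamma$ everywhere. A subsequential limit as $\varepsilon\to0$ satisfies (a).

Now fix $(\xi_0,0,s_0)\in Q'_{r/8}$, and let $\zeta_0$ be the value of $z$ there. Use the box with $\rho=\eta r$ and $\delta=\eta$. On its lid, (a) and Lemma 2.2 give $|v-\zeta_0|\le C\eta M$. For $|\zeta|\le2M$, (2.8) gives, again on the lid,
$$|V_\zeta-W-\zeta|\le CM\big(h_0/(\eta^2r)\big)^\beta\le C\eta M.$$
Moreover $|u-V_\zeta|\le5M$ in the box.

Take $\zeta=\zeta_0\pm C_1\eta M$, with $C_1$ large. The hypotheses of Lemma 3.1(i) hold, with $5M$ in place of $M$, by (2.9) and because $M\le\eta^{2/\gamma}r^{1-\beta}$. We obtain
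$$V_{\zeta_0-C_1\eta M}\le u\le V_{\zeta_0+C_1\eta M}\quad\text{on the axis}.$$
With (2.8), this proves (b) for $y\le\eta^2r$. For larger $y$, (b) follows from (a). Finally, $\Phi$ reverses the order of nonnegative functions on the axis, so (2.10) gives (c). ∎

### 3.3 Iteration

**Lemma 3.3.** *Let $\mu>0$ be a non-integer and $0\le\rho\le r$. Suppose that $\|F\|_r\le Ar^\mu$. Suppose also that for each positive $\sigma\in[\rho,r/2]$ there is a bounded solution of $Lz=0$ in $Q_\sigma$ with $\|F-z\|_\sigma\le A\sigma^\mu$. Then there is an $L$-polynomial $Z$ of degree less than $\mu$ with*
$$\|F-Z\|_\sigma\le C(n,p,\mu)A\sigma^\mu\qquad\text{for all positive }\sigma\in[\rho,r].$$

*Proof.* For $\sigma_j=2^{-j}r\ge\rho$, let $z_j$ be the given solution, with $z_0=0$. For $j\ge1$ put $e_j=z_j-z_{j-1}$, so that $\|e_j\|_{\sigma_j}\le CA\sigma_j^\mu$. Let $T_j$ be the Taylor polynomial of $e_j$ of degree $N=\lfloor\mu\rfloor$. By Lemma 2.2, in $Q_{\sigma_i}$,
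$$|e_j-T_j|\le CA\sigma_j^\mu(\sigma_i/\sigma_j)^{N+1}\ \ (j<i),\qquad |T_j|\le CA\sigma_j^\mu(\sigma_i/\sigma_j)^N\ \ (j\ge i).$$
Set $Z=\sum_jT_j$, and sum the geometric series in
$$F-Z=(F-z_i)+e_i+\sum_{j<i}(e_j-T_j)-\sum_{j\ge i}T_j.\qquad∎$$

**Corollary 3.4.** *Let $k\ge2-\kappa$, and let $\mu\in(k,k+2\kappa]$ be a non-integer. Suppose that $\sup_{Q_\sigma}|v|\le A\sigma^k$ for $\rho\le\sigma\le r$, where $A\ge1$ and $r$ is small depending on $A,k$. Then there is an $L$-polynomial $Z$ of degree less than $\mu$ such that, for these $\sigma$,*
$$\|v-Z\|_\sigma\le C\sigma^\mu,\qquad |v|\le2|Z|+C\sigma^\mu\ \text{ in }Q_{\sigma/8},\qquad|\Phi+(p-2)Z|\le C\sigma^\mu\ \text{ on }Q'_{\sigma/8}.$$
*The constant may depend on $A,k,\mu,r$, but not on $\rho$.*

*Proof.* Apply Proposition 3.2 at scale $\sigma$ with $M=A\sigma^k$. Then $\eta\le C\sigma^{2\kappa}$, so Lemma 3.3 gives the first estimate. By Lemma 2.2, $|z-Z|\le C\sigma^\mu$ in $Q_{\sigma/4}$. Now use (b) and (c). ∎

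**Lemma 3.5.** *Let $T$ be the blow-up time, $a$ a GBU point, and $A\ge1$. There are $r_1,C>0$ with the following property. If $b\in\partial\Omega$ is close to $a$, $\tau\ge0$ and $\Phi(b,T-\tau)\le A\tau$, then, for the cylinders centred at $(b,T)$,*
$$\sup_{Q_\sigma}|v|\le C\sigma^{2-\kappa}\qquad\text{for }\sqrt\tau\le\sigma\le r_1.$$

*Proof.* We choose $\theta$ small, then $\varepsilon$, then $r_1$. Let $\sigma_j=\theta^jr_1$ and $M_j=\varepsilon r_1^{1-\beta}\theta^{j(2-\kappa)}$. We can arrange that $M_j\ge A\sigma_j^2$, and that Proposition 3.2 applies to $(\sigma_j,M_j)$ with $\eta\le\theta^2$. By (2.4), we can also arrange that $|v|\le M_0$ in $Q_{\sigma_0}$.

Suppose that $|v|\le M_j$ in $Q_{\sigma_j}$ and $\tau\le\sigma_{j+1}^2$. Let $z$ be given by Proposition 3.2. Since $z$ is even in $y$,
$$z=z(0,0,-\tau)+\mathbf q\cdot\xi+O(\theta^2M_j)\quad\text{in }Q_{\sigma_{j+1}}$$
for some vector $\mathbf q$.

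By (c) and the hypothesis, $|z(0,0,-\tau)|\le C\theta^2M_j$. By (c) and $\Phi(\cdot,T-\tau)\ge0$, we have $\mathbf q\cdot\xi\le C\theta^2M_j$ for $|\xi|<\sigma_{j+1}$. Replacing $\xi$ by $-\xi$ bounds $|\mathbf q\cdot\xi|$ as well. Now (b) gives $|v|\le C\theta^2M_j\le M_{j+1}$ in $Q_{\sigma_{j+1}}$. The lemma follows by induction. ∎

### 3.4 Proof of Theorem 1

Let
$$m=\sup\Big\{k:\ \sup_{Q_\sigma}|v|=O(\sigma^k)\text{ as }\sigma\to0\Big\}.$$
Lemma 3.5, with $b=a$ and $\tau=0$, gives $\sup_{Q_\sigma}|v|=O(\sigma^{2-\kappa})$. In Section 4 we prove that $m<\infty$.

Apply Corollary 3.4 with $\rho=0$ and an admissible exponent $k>m-\kappa$. Choose $\mu>m$ so close to $m$ that $(m,\mu]$ contains no integer. By the definition of $m$, the polynomial $Z$ has no terms of degree less than $m$. Also $Z\not\equiv0$, since otherwise $\sup_{Q_\sigma}|v|=O(\sigma^\mu)$.

Hence $m\ge2$ is an integer, $Z$ is homogeneous of degree $m$, and $\sup_{Q_\sigma}|v|=O(\sigma^m)$. A second application, with $k=m$, allows us to take $\mu=m+\kappa$. This gives (1.2), with $\alpha=\kappa/2$ and
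$$P_a(\xi,\tau)=-(p-2)Z(\xi,0,-\tau).$$
The polynomial $P_a$ is nonzero because the trace determines $Z$. It is nonnegative for $\tau\ge0$ because $\Phi\ge0$ for $t\le T$. If $m$ were odd, $P_a$ would be odd in $\xi$, and hence zero. So $m=2\ell$. ∎

## 4. The vanishing order is finite

Let $a$ be a GBU point and suppose that $m=\infty$. Put $w=u_t$, $\tau=T-t>0$ and $\varphi=|\xi|^2+y^2$. Unless stated otherwise, $L^2$ norms in this section use the spatial measure $d\mathfrak m=y^{1+\beta}dx$. Since $2\gamma<\beta$,
$$y^{-1-\gamma}\in L^2(d\mathfrak m). \tag{4.1}$$

### 4.1 Pointwise bounds

Write $\mathcal C_\rho(x,t)=(B_\rho(x)\cap\Omega)\times(t-\rho^2,t]$ and $N=(n+3+\beta)/2$. We claim that, for $t<T$ close to $T$ and small $\rho$,
$$(|w|+y|\nabla w|)(x,t)\le C\rho^{-N-1}\|w\|_{L^2(\mathcal C_\rho(x,t))}. \tag{4.2}$$

Fix a small $\delta>0$. Where $y\ge\delta\rho/10$, interior estimates apply. If $y(x)<\delta\rho/10$, apply Lemma 3.1(ii) in a box of size $\rho/10$, and use interior estimates on its lid. In either case,
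$$|w(x,t)|\le C_\delta\rho^{-N}\|w\|_{L^2(\mathcal C_\rho(x,t))}+4K\delta\sup_{\mathcal C_\rho(x,t)}|w|.$$
Choose $4K\delta\le2^{-N-1}$ and iterate with radii $\rho/2,\rho/4,\dots$. Since $w$ is bounded, this removes the last term. The interior gradient estimate then gives (4.2).

By (Q3), estimate (3.2) holds for all $y>0$ when $t\le T$. Thus $y|\nabla v|+y^2|w|\le C_k(\varphi+\tau)^k$ for every $k$. Interpolating with $|w|\le C$ gives $|w|\le C_k(\varphi+\tau)^ky^{-\gamma}$. Then (4.2) gives
$$|w|+y|\nabla w|\le C_k(\varphi+\tau)^k\quad\text{for every }k. \tag{4.3}$$
Also $|\mathbf b(\nabla u)-\mathbf b(\nabla W)|\le Cy^{\beta-1}|\nabla v|\le C/y$. Interpolating again,
$$\Big|\mathbf b(\nabla u)-\frac{1+\beta}y\nu\Big|\le C+C_k(\varphi+\tau)^ky^{-1-\gamma}\quad\text{for every }k. \tag{4.4}$$

### 4.2 A Carleman estimate

Let $H$ be the closure of $C_c^\infty(\Omega)$ in $H^1(\Omega,d\mathfrak m)$. It contains all Lipschitz functions, since cutting off at $y\sim\varepsilon$ costs energy $O(\varepsilon^\beta)$. Integrating $f^2\operatorname{div}(y^\beta\nabla y)$ by parts gives Hardy's inequality
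$$\|f/y\|\le C(\|\nabla f\|+\|f\|),\qquad f\in H. \tag{4.5}$$
Let $\mathcal A=y^{-1-\beta}\operatorname{div}(y^{1+\beta}\nabla\,\cdot\,)$ be the self-adjoint operator with form domain $H$, and let $\mathcal B=\partial_\tau+\mathcal A$.

For small $r$ and $\lambda\ge2$, set $\tau_0=r^2/\lambda$ and
$$\psi=2\lambda\Big(\log\frac{\tau_0}\tau-1+\sqrt{\frac{\tau}{\tau_0}}\Big)-\frac{\varphi}{8\tau},\qquad\Theta=\tau^{1/2}e^\psi,\qquad0<\tau\le\tau_0 .$$
Outside $\{\varphi<36r^2\}$ we replace $\varphi$ by $36r^2$. The first term of $\psi$ lies between $\lambda\log(\tau_0/\tau)$ and $2\lambda\log(\tau_0/\tau)$. Moreover,
$$|\nabla\log\Theta|\le Cr/\tau,\qquad|\partial_\tau\log\Theta|+1/\tau\le Cr^2/\tau^2. \tag{4.6}$$

**Lemma 4.1.** *Let $U\in L^2(0,\tau_0;H)$ satisfy $\mathcal BU=g_0+g_1$, where $g_0$ and $yg_1$ belong to $L^2$. Suppose that $U,g_0,g_1$ are supported in $\{\varphi\le25r^2,\ \varepsilon\le\tau\le\tau_0/2\}$ for some $\varepsilon>0$. Then, with norms in $L^2(d\mathfrak m\,d\tau)$,*
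$$\|\Theta U\|+\|\Theta\nabla U\|\le Cr^{1/2}\|\Theta g_0\|+C\|\tau^{-1}\Theta\,y\,g_1\|.$$
*The constant $C$ and the required smallness of $r$ do not depend on $\lambda$ or $\varepsilon$.*

*Proof.* **Step 1: the case $g_1=0$.** Here we allow any compact support in $\{\varphi<36r^2,\ 0<\tau<\tau_0\}$; the support may meet $\partial\Omega$. By maximal regularity, $U_\tau$ and $\mathcal AU$ belong to $L^2$. In this step, integrals, inner products and the norm $\|\cdot\|_*$ use $d\mathfrak m\,d\tau/\tau$.

Let $f=e^\psi U$, $\mathbf Y=\nabla\varphi/4$ and $\omega=|\nabla\varphi|^2-4\varphi$. The function $\omega$ is smooth and vanishes to third order at $a$. The field $\mathbf Y$ is tangent to $\partial\Omega$, and $D\mathbf Y=\frac12I+O(\sqrt\varphi)$. Its weighted divergence $\mathrm d=\frac14(\Delta\varphi+2+2\beta)$ is smooth.

We have $\tau e^\psi\mathcal BU=\mathsf Sf+\mathsf Af$, where
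$$\mathsf Sf=\tau\mathcal Af+Gf,\qquad \mathsf Af=\tau f_\tau+\mathbf Y\cdot\nabla f+\tfrac12\mathrm d\,f,\qquad G=\lambda\Big(2-\sqrt{\frac\tau{\tau_0}}\Big)-\frac\varphi{16\tau}+\frac{\omega}{64\tau}.$$
Set $q=(\varphi+\lambda\tau)^{1/2}\le7r$ and
$$I=\iint\lambda\sqrt{\lambda\tau}\,f^2,\qquad J=\iint\Big(q\tau|\nabla f|^2+\frac{q^3}\tau f^2\Big).$$

At each time we have the Rellich identity
$$2\int\mathcal Af\;\mathbf Y\cdot\nabla f\,d\mathfrak m=\int\big(\mathrm d\,|\nabla f|^2-2D\mathbf Y(\nabla f,\nabla f)\big)\,d\mathfrak m .$$
To justify it for $f$ in the domain of $\mathcal A$, let $f_h$ be $f$ composed with the time-$h$ flow of $\mathbf Y$. Test $\mathcal Af$ against $(f_h-f_{-h})/h\in H$, and change variables in the term containing $f_{-h}$. The result is $\int(\mathrm d\,I_n-2D\mathbf Y+O(h))(\nabla f_h,\nabla f)\,d\mathfrak m$. Let $h\to0$.

The Rellich identity and integration by parts give
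$$2\langle\tau\mathcal Af,\mathsf Af\rangle=\iint\tau\big(|\nabla f|^2-2D\mathbf Y(\nabla f,\nabla f)-f\,\nabla f\cdot\nabla\mathrm d\big)\ge-CJ.$$
Since $(\tau\partial_\tau+\mathbf Y\cdot\nabla)(\varphi/\tau)=\omega/(4\tau)$, we also have
$$2\langle Gf,\mathsf Af\rangle=-\iint(\tau G_\tau+\mathbf Y\cdot\nabla G)f^2\ge\frac I{2r}-CJ.$$
Therefore
$$\|\Theta\mathcal BU\|^2\ge\|\mathsf Sf\|_*^2+\frac I{2r}-CJ. \tag{4.7}$$

Next, test $\mathsf Sf$ against $-qf$. Using $-G\ge q^2/(32\tau)-3\lambda$, $|\nabla q|\le C$ and $q^2\ge\tau$, we get
$$J\le C\|\mathsf Sf\|_*\|qf\|_*+C\iint\lambda qf^2\le Cr\|\mathsf Sf\|_*^2+C\iint\lambda qf^2 .$$
For every $\delta>0$ we have $\lambda q\le\delta q^3/\tau+C_\delta\lambda\sqrt{\lambda\tau}$. Hence $J\le C(r\|\mathsf Sf\|_*^2+I)$.

For small $r$, (4.7) now gives $J\le Cr\|\Theta\mathcal BU\|^2$. Since $\|\Theta U\|^2+\|\Theta\nabla U\|^2\le CJ$, Step 1 is complete.

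**Step 2: the general case.** By (4.5), $g_1\in L^2(0,\tau_0;H^*)$. Solve
$$(\mathcal B-4\tau^{-2})U_1=g_1\ \text{ in }\Omega,\qquad U_1(\tau_0)=0,$$
in the direction of decreasing $\tau$. Test with $-\tau^{-2}\Theta^2U_1$. By (4.6), the potential $4\tau^{-2}$ absorbs the derivatives of the weight. With (4.5), we obtain
$$\|\tau^{-2}\Theta U_1\|+\|\tau^{-1}\Theta\nabla U_1\|\le C\|\tau^{-1}\Theta\,y\,g_1\|. \tag{4.8}$$

Choose a cutoff $\chi(\varphi,\tau)$, supported as in Step 1 and equal to $1$ on the supports of $U$ and $g_1$, with $|\nabla\chi|+|\mathcal B\chi|\le C/\tau$. Then
$$\mathcal B(U-\chi U_1)=g_0+O\big(\tau^{-2}|U_1|+\tau^{-1}|\nabla U_1|\big).$$
Apply Step 1 to $U-\chi U_1$ and use (4.8). ∎

### 4.3 Very fast decay

Fix any $\Lambda\ge1$, take $\lambda=r^{-\Lambda}$, and let $r$ be small depending on $\Lambda$. Let $U=\chi(\varphi/r^2,\tau/\tau_0)\,w$. Here the cutoff equals $1$ on $\{\varphi\le16r^2,\ \tau\le\tau_0/4\}$ and is supported in $\{\varphi\le25r^2,\ \tau\le\tau_0/2\}$.

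By (4.3), $\Theta(|w|+y|\nabla w|)=O(\tau^k)$ for every $k$. In view of (4.1) and (4.4), all norms below are finite. Lemma 4.1 applies to $U$, after inserting and removing a cutoff near $\tau=0$.

Let $\mathcal G$ be the part of the support where $\tau^{-2}\Theta>e^{10\lambda}$. With $\theta=\tau/\tau_0$,
$$\log(\tau^{-2}\Theta)\le\lambda+3\lambda\log(1/\theta)-\varphi/(8\tau).$$
So on $\mathcal G$ we have $\theta\le e^{-3}$ and $\varphi\le24r^2\theta\log(1/\theta)<4r^2$. Since $\tau=r^{\Lambda+2}\theta$, it follows that, for $(x,t)\in\mathcal G$,
$$\varphi+\tau\le\tau^{1/(\Lambda+2)},\qquad U=w\ \text{ on }\mathcal C_\tau(x,t).$$
By (4.6), $\Theta$ varies by a bounded factor on $\mathcal C_\tau(x,t)$. Thus, whenever $U=w$ on that cylinder, (4.2) gives
$$\Theta(|w|+y|\nabla w|)(x,t)\le C\tau^{-N-1}\|\Theta U\|. \tag{4.9}$$

We have $\mathcal Bw=\big(\frac{1+\beta}y\nu-\mathbf b(\nabla u)\big)\cdot\nabla w$. On $\mathcal G$, split $\mathcal BU=g_0+g_1$ according to the two terms in (4.4). Taking $k\ge(\Lambda+2)(N+3)$ and using (4.9),
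$$|g_0|\le C|\nabla U|,\qquad\tau^{-1}\Theta\,y|g_1|\le C_\Lambda\,\tau\,y^{-1-\gamma}\|\Theta U\|.$$
Off $\mathcal G$, take $g_0=0$. There $|g_1|\le C\tau^{-1}y^{-2}$, so $\tau^{-1}\Theta\,y|g_1|\le Ce^{10\lambda}y^{-1}$.

Apply Lemma 4.1 and (4.1), and absorb the terms containing $U$. The result is
$$\|\Theta U\|\le Ce^{10\lambda}.$$
At $\tau_1=e^{-20}\tau_0$ and for $\varphi\le e^{-20}r^2$, we have $\psi\ge19\lambda$. Hence (4.9) gives $|w|\le e^{-\lambda}$ there.

We carry this bound forward to $t=T$. Let $y_r=e^{-11}r$ and $x_r=a+y_r\nu(a)$. In $B_{y_r/2}(x_r)$, the drift of $\mathcal L$ is $O(1/r)$. With $\varsigma=c\lambda/r$, the function
$$e^{-\lambda}+C\sum_{i,\pm}\exp\Big(\pm\varsigma(x-x_r)_i-\frac{\varsigma y_r}{2\sqrt n}+2\varsigma^2(\tau_1-\tau)\Big)$$
is a supersolution there for $0\le\tau\le\tau_1$. It dominates $|w|$ on the parabolic boundary. Taking $c$ small, we conclude that
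$$|w(\cdot,T)|\le C\exp(-c'r^{-\Lambda})\quad\text{in }B_{y_r/(4\sqrt n)}(x_r). \tag{4.10}$$

### 4.4 Conclusion

Let $e(x)$ be the unweighted $L^2$ average of $w(\cdot,T)$ over the ball with centre $x$ and radius $y(x)/(100\sqrt n)$. Apply (Q4), rescaled to $B_{y(x)/2}(x)$. It gives
$$e(x')\le Ce(x)^\vartheta\qquad\text{if }|x'-x|\le y(x)/10,$$
with $C,\vartheta$ independent of $x$ near $a$.

A fixed point $x_*$ on the normal through $a$ is reached from $x_r$ in $O(\log(1/r))$ such steps. So there is $\Lambda_0$, independent of $\Lambda$, such that
$$e(x_*)\le C\,e(x_r)^{\,r^{\Lambda_0}}\le C\exp(-c'r^{\Lambda_0-\Lambda}).$$
Choose $\Lambda>\Lambda_0$ and let $r\to0$. Then $e(x_*)=0$, contradicting (2.5). Hence $m<\infty$, which completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

### Part 1

Theorem 1 gives
$$\limsup_{\tau\downarrow0}\ \tau^{-1}\min_{\partial\Omega}\Phi(\cdot,T-\tau)\le\inf_ac_a .$$
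Choose $(b_j,\tau_j)$ realizing the corresponding lower limit, with $b_j\to a$. Then $a$ is a GBU point, and $\Phi(b_j,T-\tau_j)\le A\tau_j$ for some $A$.

Apply Lemma 3.5 and Corollary 3.4 at $(b_j,T)$, with $\rho=\sqrt{\tau_j}$ and $\mu=2+\kappa$. We obtain polynomials $Z_j$ of degree at most $2$, with constants independent of $j$. Since $\Phi(b_j,T)\ge0$,
$$\Phi(b_j,T-\tau_j)\ge\Phi(b_j,T-\tau_j)-\Phi(b_j,T)=(p-2)\tau_j\,\partial_sZ_j+O(\tau_j^{1+\kappa/2}).$$
For fixed small $\sigma$ and large $j$, the same corollary gives
$$\partial_sZ_j=\sigma^{-2}\big(v(b_j+\sigma\nu,T)-v(b_j+\sigma\nu,T-\sigma^2)\big)+O(\sigma^\kappa).$$
Let $j\to\infty$, then let $\sigma\to0$ and use the expansion of $v$ at $a$. This shows that $(p-2)\partial_sZ_j\to c_a$.

So the lower limit is at least $c_a$. The limit therefore exists and equals $\min_ac_a$. Conclude by (2.3). ∎

### A Hopf lemma at a singular point

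Let $a$ be a GBU point and let $R^2=|\xi|^2+y^2+T-t$. For small $r_0$, put
$$\mathcal D=\{R<r_0,\ y>R^2,\ t<T\}.$$

**Lemma 5.1.** *If $F\ge0$ and $\mathcal LF\ge0$ in $\mathcal D$, and $F\ge1$ on $\partial\mathcal D\cap\{R=r_0\}$, then $F\ge\frac12-(R^2/y)^\gamma$ in $\mathcal D$.*

*Proof.* Since $m\ge2$, (3.2) gives $|\nabla v|\le CR^2/y\le C$ in $\mathcal D$. Hence
$$\mathcal L=L+O(R)D^2+O(y^{\beta-1})D\quad\text{in }\mathcal D.$$
For $\chi=(R^2/y)^\gamma\ge R^\gamma$, direct computation gives
$$L\chi\ge\gamma(\beta-\gamma)\chi y^{-2}-C\chi R^{-2},\qquad LR^\gamma\le-\tfrac\gamma2R^{\gamma-2}.$$
Thus, for any $A>0$ and for $r_0$ small depending on $A$,
$$\mathcal L(AR^\gamma-\chi)\le-\tfrac\gamma2AR^{\gamma-2}-c\chi y^{-2}+C\chi R^{-2}.$$
The second term dominates the third when $y/R$ is small. Otherwise the first term does, if $A$ is large.

Take $Ar_0^\gamma\le\frac12$. The subsolution $\frac12+AR^\gamma-\chi$ is nonpositive on $\{y=R^2\}$ and is at most $1$ on $\{R=r_0\}$. Compare it with $F$ on $\mathcal D\cap\{t\le T-\varepsilon\}$, which stays away from $\partial\Omega$. ∎

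### Part 2

By (2.5) and the strong maximum principle, $u_t>0$ in $\Omega$ near $a$, for $t\le T$ close to $T$. Lemma 5.1 then gives $u_t\ge c>0$ wherever $R$ and $R^2/y$ are small. Hence
$$v(a+\sigma\nu,T)-v(a+\sigma\nu,T-\sigma^2)\ge c\sigma^2\quad\text{for small }\sigma.$$
In the expansion of Section 3.4, this forces $m=2$ and $\partial_sZ>0$. So $c_a>0$. ∎

### Part 3

Let $u^\lambda$ be the solution with data $u_0+\lambda g$, and let $T(\lambda)$ be its blow-up time. By (Q1) and (Q3), $T(\lambda)$ is nonincreasing. It therefore has a finite derivative at almost every $\lambda$ where it is finite. Fix such a $\lambda$, write $u=u^\lambda$, and suppose that $c_a=0$ at some GBU point.

For $\delta>0$, convexity gives $\mathcal L(u^{\lambda+\delta}-u)\ge0$. Hence $u^{\lambda+\delta}-u\ge\delta\hat g$, where $\mathcal L\hat g=0$ with initial value $g$ and zero boundary values. The function $\hat g$ is positive in $\Omega\times(0,T]$. Lemma 5.1 yields
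$$u^{\lambda+\delta}-u\ge c\delta\quad\text{where }t<T\text{ and }R,\ R^2/y\text{ are small}, \tag{5.1}$$
with $c$ and the required smallness independent of $\delta$.

Fix a small $\varepsilon>0$, let $\tau\downarrow0$, and take $\delta=\varepsilon\tau$. Consider the box based at $(a,T-\tau)$ with size $\rho=\varepsilon\sqrt\tau$ and height $\rho/(4K)$.

Since $c_a=0$, the polynomial $Z$ either has degree at least $4$ or is a quadratic form in $(\xi,y)$. By Corollary 3.4, $|v|\le C_0\rho^2$ in the box for small $\tau$, with $C_0$ independent of $\varepsilon$. Therefore
$$F:=W+\rho^2-u^{\lambda+\delta}\le M:=(C_0+1)\varepsilon^2\tau\quad\text{in the box}.$$
On the lid, (5.1) gives $F\le M-c\varepsilon\tau\le-M$, if $\varepsilon$ is small.

Lemma 3.1(i), with $\zeta=\rho^2$, gives $u^{\lambda+\delta}(a,T-\tau)\ge\rho^2>0$. So $u^{\lambda+\delta}$ has already blown up, that is,
$$T(\lambda+\varepsilon\tau)\le T(\lambda)-\tau\quad\text{for all small }\tau.$$
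Thus $T'(\lambda)\le-1/\varepsilon$ for every small $\varepsilon$, a contradiction. The remaining assertions follow from Part 1 and (1.2). ∎

## 6. Proof of Theorem 3

Let $m=2\ell$, and let $Z_0$ be the $L$-polynomial with trace $-P(\xi,-s)/(p-2)$. Let $\mathcal P$ be the space of $L$-polynomials of degree at most $m$, normed by $\|\cdot\|_1$.

We choose, in this order, $\varepsilon$ small depending on $P$, then $\varepsilon'\ll\varepsilon$, then $R$ large, and finally $r$ small. The reference time is $T=2r^2$; we show at the end that it is the blow-up time. The shooting parameter is $Y\in\mathcal P$, with $\|Y\|_1\le2\varepsilon$.

### Step 1: the initial data

Let $0\le\chi\le1$ be a radial cutoff in $\mathbb R^n$, equal to $1$ near $0$, and let $\chi_R=\chi(\xi/R,y/R)$. Using the kernel $\Gamma$, solve
$$Lz_Y=0\ \text{ for }-2<s\le1,\qquad z_Y(\cdot,-2)=\chi_R\,(Z_0+Y)(\cdot,-2)-(1-\chi_R).$$
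Then $z_Y+1$ is smooth, even in $y$, and rapidly decreasing with its derivatives. As $R\to\infty$, $z_Y\to Z_0+Y$ locally uniformly, and uniformly in $Y$.

Uniformly in $R$, the initial value of $z_Y$ is $O((1+|\xi|+y)^m)$. By the positivity of $P$, it is at most $-1$ in a region $\{|\xi|\ge R_0,\ y\le c|\xi|\}$. The Gaussian decay of $\Gamma$ therefore gives $z_Y(\xi,0,s)\le-\frac12$ for $|\xi|\ge R_1$, with $R_1$ independent of $R$. So for large $R$,
$$|z_Y-Z_0-Y|\le\varepsilon'/2\ \text{ in }Q_1,\qquad z_Y\le-c\ \text{ on }\{y=0,\ -2\le s\le0\}\setminus Q'_{1/16}. \tag{6.1}$$

Let $\chi_0$ be a fixed cutoff in the coordinate patch, with $0\le\chi_0\le1$, even in $y$ and equal to $1$ near $a$. Define on $\Omega$
$$\tilde z=r^m\Big(\chi_0\big[z_Y(\xi/r,y/r,s/r^2)+1\big]-1\Big),\qquad u_0=r^m\varrho\big(r^{-m}(W+\tilde z|_{t=0})\big).$$
Here $\varrho$ is smooth, $0\le\varrho(\theta)\le\theta_+$, and $\varrho(\theta)=\theta$ for $\theta\ge1$.

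Then $0\le u_0\in C_c^\infty(\Omega)$, $|u_0-W|\le Cr^m$, and $u_0=W+\tilde z$ for $y\ge r^2$. Let $u$ be the global solution with these data. By (Q1), it depends continuously on $Y$ in the uniform norm.

### Step 2: approximation at scale $r$

We work for $0\le t\le3r^2$. Upper comparisons reaching $\partial\Omega$ are made with the $u^{(j)}$.

Comparison with $W\pm C(r^m+t)$ gives $|v|\le Cr^2$. Next, in $\{y<r^{2/m}\}$, compare with $W\pm\Psi_1$, where $\Psi_1=Ce^{\Lambda t/r^2}(r^2+y^2)^{m/2}$. These are strict super- and subsolutions for large $\Lambda$ and small $r$, because
$$|\Delta\Psi_1|+y^{-1}|\nabla\Psi_1|+|E|\le C\Psi_1/r^2.$$
Together, the two comparisons give
$$|v|\le C(r+y)^m\quad\text{in }\Omega. \tag{6.2}$$

By (2.6) and the decay of $z_Y+1$, the function $W+\tilde z$ solves the equation up to an error $O(y^m+r^{m-1}+r^my^{\beta-1})$. In the strip $r^2<y<r^{1-\gamma}$, let
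$$\Psi_2=Cr^{m+\gamma}e^{\Lambda t/r^2}\big((y/r)^{-\gamma}+(y/r)^{m+1}\big).$$
For large $\Lambda$, (2.11) gives $L\Psi_2\ge c(y^{-2}+r^{-2})\Psi_2$. For small $r$ this dominates the error above.

Since $\nabla\tilde z$ and $\nabla\Psi_2$ are bounded in the strip, adding $\pm\Psi_2$ changes the error by $\pm L\Psi_2+O(y^{\beta-2}\Psi_2)$. So $W+\tilde z\pm\Psi_2$ are strict super- and subsolutions. By (6.2), they enclose $u$ on the parabolic boundary of the strip. Using (6.2) also for $y\le r^2$, we obtain
$$|v-\tilde z|\le Cr^{m+\gamma}(r/y)^\gamma\quad\text{for }y\le r. \tag{6.3}$$
Put $Y_r=r^mY(\xi/r,y/r,s/r^2)$. By (6.1) and (6.3),
$$\|v-Z_0-Y_r\|_r\le\varepsilon'r^m. \tag{6.4}$$

### Step 3: no blow-up away from $(a,T)$

We claim that
$$\Phi>0\quad\text{on }\big(\partial\Omega\times(0,T]\big)\setminus Q'_{r/16}. \tag{6.5}$$
At such a point, take a box of size $\rho=c_2r$ and height $\delta\rho$, truncated at $t=0$ if necessary. By (6.1), $\tilde z\le-c_1r^m$ in the box when $c_2$ is small.

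Let $\zeta=-c_1r^m/4$ and $F=u-V_\zeta$. By (2.8), (6.2) and (6.3), $F\le M=Cr^m$ in the box and $F\le-c_1r^m/4$ on the lid. Fix $\delta$, independently of $r$, so that $4K\delta M\le c_1r^m/4$. Lemma 3.1 then gives $u\le V_\zeta$ on the axis, and hence $\Phi>0$.

If the box is truncated, we must also check $F\le\bar F$ at $t=0$ in the proof of that lemma. Here $\bar F\ge-4KMy/\rho$. Where $u_0=0$, we have $F=-V_\zeta\le-y\le\bar F$. Where $u_0>0$, we have $F\le-c_1r^m/2\le\bar F$. This proves (6.5).

### Step 4: shooting

Let $\mu=m+\kappa$, and let $\Pi$ be the orthogonal projection of $L^2(Q_1)$ onto $\mathcal P$. It is bounded for $\|\cdot\|_1$. For $0<\rho\le r$, define the continuous maps
$$\mathcal N(Y,\rho)=\sup_{\rho\le\sigma\le r}\frac{\|v-Z_0\|_\sigma}{r^m(\sigma/r)^\mu},\qquad \mathcal H(Y,\rho)=\Pi\big[(v-Z_0)(\rho\xi,\rho y,\rho^2s)\big].$$

*Claim.* If $\mathcal N\le\varepsilon$ and $\mathcal H=0$, then $\mathcal N<\varepsilon$ and $\|Y\|_1<2\varepsilon$.

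First, $\mathcal N\le\varepsilon$ implies
$$\sup_{Q_\sigma}|v|\le C\sigma^m\quad\text{for }\rho\le\sigma\le r, \tag{6.6}$$
with $C$ independent of $\rho$ and $r$. Indeed, by (6.2) the bound $C_1\sigma^m$ holds at $\sigma=r$. If it holds at a scale $\sigma\ge\rho$, then Proposition 3.2(a),(b), Lemma 2.2 and $\|v\|_\sigma\le C\sigma^m$ give
$$|v|\le C(1+\eta C_1)\sigma^m\le C_1(\sigma/8)^m\quad\text{in }Q_{\sigma/8},$$
provided $C_1$ is large and $r$ is small. Induction proves (6.6).

By (6.6), the errors in Proposition 3.2 at these scales are at most
$$C\sigma^{m+2\kappa}\le\varepsilon'r^m(\sigma/r)^\mu. \tag{6.7}$$
In view of (6.4), Lemma 3.3 applies to $v-Z_0-Y_r$. It gives $Z\in\mathcal P$ with
$$\|v-Z_0-Z\|_\sigma\le C\varepsilon'r^m(\sigma/r)^\mu\qquad(\rho\le\sigma\le r),$$
where $C$ depends only on $n,p,m$.

The condition $\mathcal H=0$ now gives $\|Z\|_\rho\le C\varepsilon'r^m(\rho/r)^\mu$. Since $\deg Z\le m<\mu$, the analogous bound holds at every scale $\sigma\ge\rho$. Hence $\mathcal N\le C\varepsilon'<\varepsilon$. By (6.4), $\|Y\|_1\le\mathcal N+\varepsilon'<2\varepsilon$. This proves the claim.

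The claim says that $\mathcal H$ has no zero on the relative boundary of the open set
$$\mathcal O=\{(Y,\rho)\in\mathcal P\times(0,r]:\ \|Y\|_1<2\varepsilon,\ \mathcal N(Y,\rho)<\varepsilon\}.$$
By homotopy invariance, the Brouwer degree of $\mathcal H(\cdot,\rho)$ on the slice $\mathcal O_\rho$ does not depend on $\rho$.

By (6.4), $\mathcal O_r$ contains the ball of radius $\varepsilon/2$, and $r^{-m}\mathcal H(Y,r)=Y+O(\varepsilon')$. So the degree is $1$, and every slice is nonempty. Letting $\rho\to0$ and using compactness, we find $Y$ with $\mathcal N(Y,\rho)\le\varepsilon$ for all $\rho>0$.

### Step 5: conclusion

For this $Y$, Proposition 3.2(a),(c), Lemma 2.2 and (6.7) give
$$|\Phi-P(\xi,T-t)|\le C\varepsilon\,\sigma^m(\sigma/r)^\kappa\quad\text{on }Q'_{\sigma/8},\qquad0<\sigma\le r,$$
with $C$ depending only on $n,p,m$. Thus $\Phi(a,T)=0$. For small $\varepsilon$, we also have $\Phi\ge P/2>0$ at every other point of $Q'_{r/16}$ with $t\le T$.

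Since $\Phi(a,T)=0$, the blow-up time $T^*$ is at most $T$. At any GBU point $b$ we have $\Phi(b,T^*)=0$, by (2.4). Together with (6.5), this forces $(b,T^*)=(a,T)$.

The last display shows that $P_a=P$ and that $\Phi=(1+o(1))P$ as $x\to a$, $t\uparrow T$. The stated rate follows from (2.3). ∎
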